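\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\hG}{\widehat G}
\newcommand{\hT}{\widehat T}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\tW}{\widetilde W}
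\newcommand{\rb}{\bar\rho}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\title{Equivariant multiplicities and Serre weights for unramified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the weight part of Serre's conjecture, as formulated by Gee, Herzig and Savitt, for sufficiently generic tame parameters on definite unitary groups of any rank, without assuming that the group splits at $p$. We deduce this from a local theorem for every unramified group with simply connected derived group and connected center: a patching functor which detects one obvious Serre weight detects exactly the predicted weights. The proof attaches to each weight an equivariant multiplicity on an Iwahori local model and identifies it with a coefficient in Lusztig's character formula.
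\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\Z_p$. A \emph{Serre weight} is an irreducible mod $p$ representation $F(\lambda)$ of $G(\F_p)$. The weight part of Serre's conjecture asks for which Serre weights a given mod $p$ Galois representation is modular, and the answer should depend only on the $L$-parameter $\rb$ at $p$. For tamely ramified $\rb$, Herzig \cite{He} proposed an explicit answer for $\mathrm{GL}_n$, and Gee--Herzig--Savitt \cite{GHS} extended it to unramified groups. When $\rb$ is generic, their set is
\begin{equation}\label{W?}
W^?(\rb)=\{F(\lambda)\mid \rb|_{I_{\Q_p}}\cong\tau(w,\lambda'+\eta)\text{ for some }w\in W\text{ and some dominant }\lambda'\uparrow\lambda\}
\end{equation}
(see \cite[\S10.1]{GHS}; the notation is recalled below). The weights for which one can take $\lambda'=\lambda$ are called \emph{obvious}. They are explained by lifts of $\rb$ which come from a torus. The others have no such explanation, and the main difficulty is to show that they are modular.

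For $\mathrm{GL}_n$, that is, for unitary groups which split at $p$, the generic case was proved by Le--Le Hung--Levin--Morra \cite{LLLM}; see \cite{LL} for $\mathrm{GL}_n$ over CM fields and \cite{LLLee} for $\mathrm{GSp}_4$. Kozio\l--Morra \cite{KM} treated unitary groups of rank two at inert primes. Weight elimination, which gives an upper bound for the set of modular weights, is now available for all unramified groups by work of Bhatt--Gee--Kisin \cite{BGK}. As far as we know, modularity of the predicted weights has remained open for all other groups, including $\mathrm U(3)$ at an inert prime.

The argument of \cite{LLLM} uses two difficult facts. Certain potentially crystalline deformation rings are domains, and the torus fixed points on the components of an affine Springer fiber are known, by Boixeda Alvarez \cite{BA}. In this paper, we give an argument which uses neither and which is uniform in $G$.

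The Taylor--Wiles method attaches to each Serre weight $F$ an effective cycle $Z_F$ on the deformation space of $\rb$, which is nonzero exactly when $F$ is modular. We call a collection of cycles with the resulting formal properties a \emph{Breuil--M\'ezard system} (Definition \ref{BM}), and we set $W(Z)=\{F\mid Z_F\neq0\}$.

\begin{thm}\label{main}
Suppose that $G$ has simply connected derived group and connected center. There is a constant $\delta$, depending only on the Coxeter number of $G$, with the following property. Let $\rb$ be a tame $\delta$-generic $L$-parameter and let $Z$ be a Breuil--M\'ezard system for $\rb$. If $W(Z)$ contains one obvious weight, then
\[W(Z)=W^?(\rb).\]
The same equality holds for any effective solution $Z$ of the Breuil--M\'ezard equations for Hodge type $\eta$ and tame inertial types.
\end{thm}

The group need not be split and may be exceptional. We do not construct Breuil--M\'ezard systems for general $G$. For unitary groups they come from patching, and we obtain the following global result.

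\begin{thm}\label{unitary}
Let $K$ be a CM field in which $p$ is unramified, with maximal totally real subfield $K^+$. Let $\mathbf G$ be the unitary group of a definite Hermitian space of rank $n\geq2$ over $K$, unramified at the places above $p$. Let $\bar r:G_K\to\mathrm{GL}_n(\F)$ be automorphic for $\mathbf G$ and absolutely irreducible on $G_{K(\zeta_p)}$, and suppose that its $L$-parameter $\rb$ at $p$ is tame and $\delta$-generic. Assume one of the following.
\begin{enumerate}
\item $\bar r$ is modular of some obvious weight.
\item $\mathbf G$ is quasi-split at all finite places, and the restrictions of $\bar r$ to the places above $p$ satisfy the polynomial genericity condition of \cite[\S1.3]{LLLM}.
\end{enumerate}
Then the set of modular Serre weights of $\bar r$ is $W^?(\rb)$.
\end{thm}

Each place of $K^+$ above $p$ may be split or inert in $K$. The proof of Theorem \ref{unitary} uses the endoscopic classification for unitary groups \cite{Mok,KMSW}, and so shares the dependence of those works on the twisted weighted fundamental lemma. Theorem \ref{main} does not use it.

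\begin{rmk}
The proof extracts one number $m(Z_F)$ from each cycle. Kisin modules with tame descent data are governed by parahoric local models \cite{CL}, on which the dual torus acts, and $m$ is an equivariant multiplicity for this action. It vanishes on the special fiber of any component of a deformation ring which has no fixed point in characteristic zero. We therefore never need to know what those components are, or which of them are automorphic. The remaining components come from a torus, and they force $m(Z_F)$ to be a Fourier coefficient of the Brauer character of $F$ times the Weyl denominator (Theorem \ref{formula}). For $F\in W^?(\rb)$ this coefficient is, up to sign, the value at $1$ of a nonzero Kazhdan--Lusztig polynomial.
\end{rmk}

\begin{rmk}
Equivariant localization on degenerations of flag varieties was brought to the Breuil--M\'ezard conjecture by Feng--Le Hung \cite{FL}, who construct cycles from modular characters; see also Bartlett \cite{Bar}. We apply localization at a single point, to cycles which are given by patching. Our local models are those of \cite{LLLM}, for a general group, and we compare them with deformation rings by an explicit change of coordinates in place of Elkik approximation. The use of Frobenius as an expanding map on the building goes back to Pappas--Rapoport \cite{PR}. The elimination argument in \S\ref{elimsec} follows \cite{LLL}.
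\end{rmk}

\subsection{Overview of the paper}
In Section 2, we introduce the local models and compute the equivariant multiplicities of their formal branches. In Section 3, we attach a point of a local model to each tamely potentially semistable lift of $\rb$. In Section 4, we identify the deformation rings with unions of formal branches. In Section 5, we prove the character formula and deduce Theorems \ref{main} and \ref{unitary}.

\subsection{Notation}
Let $E\subset\overline\Q_p$ be a finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge $E$ whenever convenient. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, and Hodge--Tate cocharacters are taken with respect to the inclusion $E\subset\overline\Q_p$. We write $Z(N)$ for the top-dimensional cycle of a module $N$.

Let $G$ be as in Theorem \ref{main} and not a torus, and set $\Gamma=G(\F_p)$. Let $(\hG,\widehat B,\hT)$ be the pinned dual group over $\cO$, with Lie algebra $\hg$, roots $\Phi$ and Weyl group $W$. Set $d=\#\Phi^+$ and ${}^LG=\hG\rtimes\langle\pi\rangle$, where $\pi$ is the arithmetic Frobenius of an unramified splitting field. An $L$-parameter is a continuous homomorphism $G_{\Q_p}\to{}^LG(R)$ compatible with the projections to $\langle\pi\rangle$.

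Let $X=X_*(\hT)$, the weight lattice of $G$, and let $Q\subset X$ be the root lattice of $G$. By our hypotheses, $X/Q$ is torsion free and there is $\eta\in X$ with $\langle\alpha,\eta\rangle=1$ for all simple $\alpha\in\Phi$. Set $|\nu|=\max_\alpha|\langle\alpha,\nu\rangle|$ and $h=|\eta|+1$. The word \emph{bounded} and the symbol $O(\cdot)$ always refer to constants depending only on $h$. The constant $\delta$ is chosen after all of them.

The groups $W_a=Q\rtimes W\subset\tW=X\rtimes W$ act on $X_{\mathbb R}$, and $t_\nu$ is translation by $\nu$. The base alcove $\cC$ is defined by $0<\langle\alpha,\cdot\rangle<1$ for $\alpha>0$. Its stabilizer in $\tW$ is isomorphic to $X/Q$. Since this group is torsion free, every point of $\cC$ has trivial stabilizer. The set $\Adm(\eta)$ consists of the elements lying below some $t_{y\eta}$, $y\in W$, in the Bruhat order. Put $\sigma=p\pi^{-1}$ on $X$, and $\sigma(b)=\sigma b\sigma^{-1}$ for $b\in\tW$.

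For $g=t_\mu w\in\tW$, let $a_g=(\sigma-w)^{-1}\mu$ be the unique solution of $g(a)=\sigma(a)$. Choose $e=p^r-1$ with $ea_g\in X$, and let $\omega_e$ be the character by which inertia acts on $(-p)^{1/e}$. We set
\[\tau(g)=\tau(w,\mu)=(ea_g)\circ\omega_e:I_{\Q_p}\to\hT(\cO),\]
and use the same symbol for its reduction. Every tame inertial type has this form, and $\tau(g)\cong\tau(g')$ if and only if $a_{g'}\in\tW a_g$. Let $T_w$ be the maximal torus of $G_{\F_p}$ of type $w$. The characters $\theta_\mu$ of $T_w(\F_p)$ are indexed by $\mu\in X/(\sigma-w)X$. Let $V(g)=\sgn(w)R_{T_w}(\theta_\mu)$ be the Deligne--Lusztig character. An irreducible $E$-representation $V$ of $\Gamma$ occurs in some $V(g)$, and $\tau(V):=\tau(g)$ is well defined. If $a_g\in\cC$, then $V(g)$ is irreducible and is the only $V$ of type $\tau(g)$ \cite[\S\S6--7]{DL}.

Throughout, $\rb$ is a tame $L$-parameter over $\F$ which is \emph{$\delta$-generic}. This means that
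\[\rb|_{I_{\Q_p}}\cong\tau(\bar g),\qquad \bar g=t_{\bar\mu}\bar w,\qquad \delta<\langle\alpha,\bar\mu\rangle<p-\delta\ \text{ for all }\alpha>0.\]
In particular $p>2\delta$. Set $\bar a=a_{\bar g}$. We say that $g=t_\mu w$ is \emph{close to} $\bar g$ if $|\mu-\bar\mu|$ is bounded. In that case $a_g\in\cC$, and each $\langle\alpha,a_g\rangle$ is at distance at least $(\delta-O(1))/p$ from $\Z$.

\begin{lemma}\label{types}
Let $g$ be close to $\bar g$. If $\tau(g')\cong\tau(g)$, then $g'=\sigma(b)gb^{-1}$ for some $b\in\tW$. If moreover $g'$ is close to $\bar g$ and $g'\in W_ag$, then $g'=g$.
\end{lemma}
\begin{proof}
Write $a_{g'}=ba_g$. Then $g'$ and $\sigma(b)gb^{-1}$ agree at $a_{g'}$, which has trivial stabilizer. In the second case $b$ stabilizes $\cC$, and its class in $X/Q$ is killed by the injective map $\sigma-1$.
\end{proof}

\section{Local models}

In this section, we define a degeneration of the flag variety of $\hG$ and attach a numerical invariant to its formal branches.

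Set $P=v+p$. Let $\cG$ be the dilatation of $\hG_{\cO[v]}$ along the opposite Borel subgroup $\widehat B^-$ at $v=0$, and put
\[L^+\cG(R)=\cG(R[v]^\wedge_P),\qquad L\cG(R)=\cG(R[v]^\wedge_P[1/P]).\]
If $R$ is $p$-adically complete, then $L^+\cG(R)$ is the Iwahori group
\[\cI(R)=\{k\in\hG(R[\![v]\!])\mid k\bmod v\in\widehat B^-(R)\}.\]
We write $\cI^+$ for the kernel of $\cI\to\hT$. The generic fiber of $L\cG/L^+\cG$ is the affine Grassmannian with parameter $P$, and the special fiber is the affine flag variety. We represent $g=t_\mu w$ by $\dot g=v^\mu\dot w$. The $\hT$-fixed points of the affine flag variety are then the elements of $\tW$.

Let $M(\eta)$ be the closure of the orbit of $P^\eta$ in the generic fiber. It is flat and projective over $\cO$ and stable under $L^+\cG$.

\begin{thm}[Pappas--Zhu \cite{PZ}]\label{PZ}
The special fiber of $M(\eta)$ is reduced, and is the union of the $\cI$-orbits of the elements of $\Adm(\eta)$.
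\end{thm}

Suppose that $A\in L\cG(R)$ represents a point of $M(\eta)$. Then
\begin{equation}\label{poles}
P^h\Ad(A)^{\pm1}\text{ is integral, and the image of }P^{-\eta}A\text{ in }\hG^{\rm ab}\text{ is integral}.
\end{equation}
Indeed, these are closed conditions which hold on the generic fiber.

\begin{defn}
For $a\in X_\Q$, define $(1-P/p)^a\in\hT(E[\![P]\!])$ by the binomial series. Let $M_a\subset M(\eta)$ be the closure of $(1-P/p)^a\cdot\hG_E\cdot P^\eta$. For $z\in\Adm(\eta)$, let $S_z$ be the completed local ring of $M(\eta)$ at $z$, and let $S_{a,z}$ be the quotient of $S_z$ defined by $M_a$.
\end{defn}

The scheme $M_a$ is stable under $\hT$, and its generic fiber is equivariantly isomorphic to $\hG/\widehat B^-$. The fixed points of the generic fiber are the points $P^{y\eta}$, $y\in W$. The point $P^{y\eta}$ has tangent weights $y\Phi^+$ and specializes to $t_{y\eta}$. Each ring $S_{a,z}$ is flat over $\cO$, and is zero or equidimensional of dimension $d+1$.

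\subsection{Equivariant multiplicities}
Let $\cY$ be the scheme-theoretic union of the translates $z^{-1}M(\eta)_\F$ for $z\in\Adm(\eta)$, and let $\cU$ be its completed local ring at the base point. Translation by $z^{-1}$ makes $S_z/\varpi$ a quotient of $\cU$. This is $\hT$-equivariant if $z$ is a translation, and in general it is equivariant up to an element of $W$.

We need the equivariant multiplicities of Joseph and Rossmann (see \cite[\S4]{Br}) for complete local rings, so we include the construction. An equivariant module is a finitely generated module with compatible $X^*(\hT)$-gradings modulo all powers of the maximal ideal. Its associated primes are $\hT$-stable: after extending the residue field to $\overline\F_p$, they form a finite set on which the divisible group of Teichm\"uller points of $\hT$ acts. Hence an equivariant $\cU$-module has a finite filtration whose graded pieces are twists of modules $\cU/\fq$, with $\fq$ a stable prime.

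Let $N$ be an equivariant $\cU$-module. Since the fixed points of $\cY$ are isolated, there are homogeneous $f_1,\dots,f_s\in\cU$ of nonzero weights $\chi_1,\dots,\chi_s$ such that $N/(f)N$ has finite length. Using Koszul homology, set
\[\ch N=\frac{\sum_i(-1)^i\ch H_i(f;N)}{\prod_j(1-e^{\chi_j})}.\]
Adding one more $f_j$ multiplies the numerator and denominator by the same factor. So $\ch N$ is independent of choices and additive in $N$. Substituting $\exp(\epsilon\chi)$ for $e^\chi$ turns it into a Laurent series in $\epsilon$, whose coefficients are rational functions on $X_\Q$.

\begin{lemma}
The pole of $\ch N$ has order at most $\dim N$. If $\dim N\leq d$, the coefficient of $\epsilon^{-d}$ depends only on the $d$-dimensional cycle of $N$.
\end{lemma}
\begin{proof}
For the first claim we induct on the dimension, and may take $N=\cU/\fq$. If $\fq$ is not maximal, there is a homogeneous $f\notin\fq$ of weight $\chi\neq0$, and $(1-e^\chi)\ch N=\ch(N/fN)$. The second claim follows by additivity, since a twist does not change the leading coefficient.
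\end{proof}

We define $m(Z(N))$ to be this coefficient multiplied by $\prod_{\alpha>0}\alpha$. Thus $m$ is an additive function on the $\hT$-stable $d$-dimensional cycles of $\Spec\cU$.

\begin{prop}\label{branch}
Let $\fp$ be a minimal prime of $S_{a,z}$, and let $C=Z(S_{a,z}/(\fp,\varpi))$.
\begin{enumerate}
\item If $z$ is not of the form $t_{y\eta}$, then $m(C)=0$.
\item If $z=t_{y\eta}$, then $\fp$ is the only minimal prime and $m(C)=\sgn(y)$.
\end{enumerate}
\end{prop}
\begin{proof}
The module $N=S_{a,z}/\fp$ is equivariant and flat over $\cO$. Let $f_1,\dots,f_s$ be homogeneous generators, of nonzero weights, of the ideal of the fixed locus. This locus is finite over $\cO$, so the $H_i(f;N)$ are finite $\cO$-modules. The long exact sequence for multiplication by $\varpi$ gives
\[\sum(-1)^i\ch H_i(f;N/\varpi)=\sum(-1)^i\ch H_i(f;N[1/p]).\]
In case (1), no fixed point of the generic fiber specializes to $z$, so the right side is zero.

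In case (2), Theorem \ref{PZ} shows that $M(\eta)_\F$ is a single $\cI$-orbit near $z$. Hence $S_z$ is a power series ring over $\cO$ in homogeneous variables whose weights are negative on $y\eta$. Its weight zero part is $\cO$, so a stable prime not containing $\varpi$ lies in the ideal generated by these variables. In other words, every component of $\Spec S_{a,z}$ contains $P^{y\eta}$. This is a regular point, so there is only one component. Computing the Koszul homology at that point gives $\ch(N/\varpi)=\prod_{\alpha>0}(1-e^{-y\alpha})^{-1}$, and so $m(C)=\sgn(y)$.
\end{proof}

\section{Kisin modules for $L$-groups}

In this section, we describe the lifts of $\rb$ by elements of the loop group.

\subsection{\'Etale $\varphi$-modules}
Let $G_\infty\subset G_{\Q_p}$ be the subgroup fixing a compatible system of $p$-power roots of $-p$. It is the absolute Galois group of $\F_p(\!(v)\!)$. Let $\cO^{\rm ur}$ be the completed maximal unramified extension of $\Z_p(\!(v)\!)^\wedge$, with $\varphi(v)=v^p$.

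Let $R$ be a finite local $\cO$-algebra. A \emph{period} of $\rho:G_\infty\to{}^LG(R)$ is an element $Y\in{}^LG(R\otimes_{\Z_p}\cO^{\rm ur})$ with $\gamma(Y)=Y\rho(\gamma)$ for all $\gamma$. The ring $R\otimes_{\Z_p}\cO^{\rm ur}$ is a product over the embeddings of the splitting field in $E$, and we require $Y$ to lie in $\hG$ on the factor given by the inclusion. Then
\[\varphi(Y)=\pi BY\qquad\text{with }B\in\hG(R(\!(v)\!)^\wedge).\]
Replacing $Y$ by $kY$ replaces $B$ by $\sigma(k)Bk^{-1}$, where $\sigma=\pi^{-1}\circ\varphi$. This agrees with the action of $\sigma$ on $\tW$.

The centralizer of $\tau(\bar g)$ is $\hT$, so we may assume that $\rb$ sends inertia to $\hT$ and Frobenius to $\pi\bar w\hT$. It then has a period $\bar Y=v^{\bar a}Y_0$, with $Y_0$ defined over $\F\otimes\overline\F_p$ and normalizing $\hT$. The corresponding matrix $\bar B$ is a representative of $\bar g$.

By Fontaine's equivalence and the smoothness of $\hG$, the lifts of $\rb|_{G_\infty}$ to an Artinian ring $R$ correspond to the pairs $(B,Y)$ lifting $(\bar B,\bar Y)$, modulo the elements $k\in\hG(R(\!(v)\!))$ lifting $1$. For a given $B$, the periods lifting $\bar Y$ form a torsor under $\ker(\hG(R)\to\hG(\F))$.

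\begin{lemma}\label{contract}
Let $\Theta=\Ad(\bar B)^{-1}\circ\sigma$, acting on $\hg_\F(\!(v)\!)$. Then $\Theta$ preserves $\Lie\cI$, and $\Theta-1$ is bijective on $\Lie\cI^+$. If $(\Theta-1)H$ has a pole of bounded order, then $H\in\Lie\cI$.
\end{lemma}
\begin{proof}
Give $v^j\hg_\alpha$ the valuation $j-\langle\alpha,\bar a\rangle$, for $\alpha\in\Phi\cup\{0\}$. Then $\Lie\cI$ and $\Lie\cI^+$ are defined by $\val\geq0$ and $\val>0$. Since $\bar g(\bar a)=\sigma(\bar a)$, the operator $\Theta$ multiplies valuations by $p$. This gives the first two claims. If $\val H<0$, then $\val((\Theta-1)H)=p\val H\leq-\delta+O(1)$.
\end{proof}

\begin{lemma}\label{rigid}
Let $R$ be an Artinian local $\F$-algebra with residue field $\F$. Let $B,B'$ be lifts of $\bar B$ such that $\bar B^{-1}B$ and $\bar B^{-1}B'$ represent points of $\cY(R)$. Suppose that $B'=\sigma(k)Bk^{-1}$, where $k$ lifts $1$. Then $k\in\cI(R)$, and the two points differ by an element of $\hT(R)$ lifting $1$.
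\end{lemma}
\begin{proof}
If $k\in\cI^+(R)$, then $\bar B^{-1}\sigma(k)\bar B\equiv1\bmod v^\delta$, as one checks on root groups. By \eqref{poles}, and since $\hG\to\hG^{\rm ad}\times\hG^{\rm ab}$ is an \'etale isogeny, it follows that $B^{-1}\sigma(k)B\in\cI(R)$. Therefore any $k\in\cI(R)$, with image $t\in\hT(R)$, changes the coset $B\cI(R)$ into $\sigma(t)B\cI(R)$. So the second claim follows from the first.

For the first claim, we induct on the length of $R$. Let $J$ be a nonzero ideal killed by the maximal ideal. Modifying $B$ by an element of $\cI(R)$, we may assume that $k=1+H$ with $H\in J\otimes\hg_\F(\!(v)\!)$. Then $B^{-1}B'=1+(\Theta-1)H$. By \eqref{poles}, the pole of $(\Theta-1)H$ has bounded order, and Lemma \ref{contract} applies.
\end{proof}

\subsection{Descent data}
Let $g=t_\mu w$ be such that $a=a_g$ lies in $\cC$. Take $e=p^r-1$ with $r$ sufficiently divisible, and set $u=v^{1/e}$. Let $S$ be a complete local Noetherian flat $\cO$-algebra and let $A\in L\cG(S)$. Then $A'=v^{-a}Av^a$ lies in $\hG(S[1/p][\![u]\!])$, and its constant term $A_0$ lies in $\hT(S[1/p])$. Put $\psi(k)=\dot w^{-1}\sigma(k)\dot w$. By $u$-adic iteration, there is a unique $\Psi'\in\hG(S[1/p][\![u]\!])$ with
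\begin{equation}\label{psi}
\Psi'\equiv1\bmod u,\qquad\Psi'=\psi(A'^{-1}\Psi'A_0).
\end{equation}
We set $\Psi_A=v^a\Psi'v^{-a}$. This is a series in $v$, since $v^a\psi(k)v^{-a}=\dot g^{-1}\sigma(v^akv^{-a})\dot g$.

\begin{prop}\label{kisin}
Let $\rho:G_{\Q_p}\to{}^LG(\cO)$ be a potentially semistable lift of $\rb$, of Hodge type $\eta$ and tame inertial type $\tau$. After enlarging $E$, the following hold.
\begin{enumerate}
\item $\tau\cong\tau(g)$, where $g=\bar gz^{-1}$ and $z\in\Adm(\eta)$.
\item $\rho|_{G_\infty}$ has a period lifting $\bar Y$ with matrix $B=\dot gA$, where $A\in L\cG(\cO)$ represents a point of $M(\eta)$.
\item $\Psi_A$ converges near $v=-p$, and $\Psi_A^{-1}A$ represents a point of $M_{a_g}(E)$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\tau=\tau(g)$, at first with any $g=t_\mu w$, and set $a=a_g$. Then $\rho$ is semistable over $L=\Q_{p^r}((-p)^{1/e})$. We use the following results of Kisin (\cite[\S\S1.2, 2.1]{K1}, \cite[\S1.2]{K2}), in covariant form.
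\begin{itemize}
\item The \'etale $\varphi$-module of a lattice in a semistable representation of $G_L$ contains a unique free $\Z_{p^r}[\![u]\!]$-lattice $\fM$ with $\varphi^*\fM[1/P]=\fM[1/P]$. This is a tensor functor, exact away from the closed point.
\item $D=(\fM/u\fM)[1/p]$ is Fontaine's module $D_{\rm st}$, and the position of $\fM$ relative to $\varphi^*\fM$ at $P=0$ is given by the Hodge--Tate weights.
\item In the crystalline case, the $\varphi$-equivariant section of $\fM\otimes\Q_{p^r}[\![u]\!]\to D$ is meromorphic on the open unit disc. It identifies the completions of $\varphi^*\fM$ and $\fM$ at $P=0$ with $D_L\otimes L[\![P]\!]$ and $\mathrm{Fil}^0(D_L\otimes L(\!(P)\!))$.
\end{itemize}

Apply this to $\rho$ composed with each representation of ${}^LG$. By uniqueness, $\fM$ is stable under $\mathrm{Gal}(L/\Q_p)$, so it descends to a $\mu_e$-equivariant $\cO[\![u]\!]$-lattice. We obtain an equivariant $\hG$-torsor on the punctured spectrum of $\cO[\![u]\!]$, which extends over the closed point by \cite[Th\'eor\`eme 6.13]{CS}. As $e$ is prime to $p$, an equivariant torsor is determined, after enlarging $E$, by the action of $\mu_e$ on its fiber $D$. This action is $\tau$. Hence there is a period $Y$ of $\rho|_{G_\infty}$ such that $(v^{-a}Y)^{-1}$ is a basis of $\fM$ in every representation. Write $B=\dot gA$ and $A'=v^{-a}Av^a$. Then
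\[\varphi(v^{-a}Y)=\pi\dot wA'\cdot v^{-a}Y.\]
So $A'\in\hG(\cO[\![u]\!][1/P])$, and $A'$ has relative position $\eta$ along $P=0$.

Next we locate $a$. Let $\mathrm{dist}$ be the metric on the reduced building of $\hG$ over $\F(\!(v)\!)$ which is given by $|\cdot|$ on apartments. The map $\sigma$ multiplies distances by $p$. The reduction of $A$ moves $a$ by at most $h$, so the reduction of $B$ sends $a$ to within $h$ of $\sigma(a)$. Write the reduction of $Y$ as $k\bar Y$ and set $x=k^{-1}a$. Then $\mathrm{dist}(\bar Bx,\sigma x)\leq h$, while $\bar B\bar a=\sigma\bar a$. Thus
\[p\cdot\mathrm{dist}(x,\bar a)=\mathrm{dist}(\sigma x,\bar B\bar a)\leq h+\mathrm{dist}(x,\bar a).\]
By genericity, $x\in\cC$. It follows that $k\in\dot b\,\cI(\F)$ for some $b\in\tW$. Replacing $(g,Y)$ by $(\sigma(b)^{-1}gb,\dot b^{-1}Y)$, we may assume that $a\in\cC$ and $k\in\cI(\F)$. Since $v^{-a}\cI(\cO)v^a\subset\hG(\cO[\![u]\!])$, a change of basis then makes $k=1$.

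For $a\in\cC$, the condition $v^{-a}Av^a\in\hG(E[\![u]\!])$ says that $A$ is integral at $v=0$ and lies in $\widehat B^-$ modulo $v$. This is the correspondence of \cite{CL} between descent data and Iwahori level structure. So $A\in L\cG(\cO)$, and $A$ represents a point of $M(\eta)$. Its reduction is $z=g^{-1}\bar g$, which is admissible by Theorem \ref{PZ}. This proves (1) and (2).

The monodromy operator is nilpotent and centralizes $\tau$, so it is zero. Let $\Xi$ be the matrix of the $\varphi$-equivariant section. It satisfies $A'\Xi=\psi(\Xi)A_0$, so $\Psi'=\psi(\Xi)$. By the third result above, $\Psi'$ is holomorphic and invertible at $u=(-p)^{1/e}$, and $\Psi'^{-1}A'=A_0\Xi^{-1}$ represents a point of the orbit $\hG\cdot P^\eta$ there. Finally, $v^a$ differs from $(1-P/p)^a$ by a constant element of $\hT$. This proves (3).
\end{proof}

\section{Deformation rings}

In this section, we transfer Proposition \ref{branch} to Galois deformation rings. Let $R_{\rb}$ be the universal lifting ring of $\rb$. For a tame type $\tau$, let $R^\tau$ be its reduced, $\cO$-flat quotient parametrizing potentially semistable lifts of type $(\eta,\tau)$. It is zero or equidimensional of dimension $1+\dim\hG+d$ \cite[Theorem A]{BG}. Let $\cR$ be the profinite $\cO$-algebra which represents the lifts of $\rb|_{G_\infty}$.

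\begin{lemma}\label{restrict}
The map $\cR\to R_{\rb}$ is surjective.
\end{lemma}
\begin{proof}
We must show that a cocycle $c:G_{\Q_p}\to\hg_\F$ which vanishes on $G_\infty$ is zero. Let $L/\Q_p$ be a finite tame Galois extension which contains $\mu_p$ and trivializes $\rb$. Then $c|_{G_L}$ is an equivariant homomorphism which kills $G_L\cap G_\infty$. The extension $L(\mu_{p^\infty},(-p)^{1/p^\infty})/L$ has group $\Z_p(1)\rtimes(1+p\Z_p)$, and $G_L\cap G_\infty$ is the preimage of the second factor. So $c|_{G_L}$ factors through $\F_p(1)$. By genericity, the cyclotomic character does not occur in $\hg_\F$, and so $c|_{G_L}=0$. Since $G_LG_\infty=G_{\Q_p}$, we get $c=0$.
\end{proof}

Fix $z\in\Adm(\eta)$, and set $g=\bar gz^{-1}$ and $a=a_g$. For $R$ Artinian, let $\cD(R)$ be the set of pairs $(A,Y)$, where $A\in L\cG(R)$ lifts $\dot g^{-1}\bar B$ and represents a point of $M(\eta)$, and $Y$ is a period for $\dot gA$ lifting $\bar Y$.

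\begin{prop}\label{chart}
There is a power series ring $S=S_z[\![x_1,\dots,x_{\dim\hG}]\!]$ and a map $\Spf S\to\cD$ over $S_z$ such that $\cR\to S$ is surjective and $\cD\to\Spf\cR$ factors through $\Spf S$.
\end{prop}
\begin{proof}
The map $\cD\to\Spf S_z$ is formally smooth. Its relative tangent space $\mathfrak d$ is an extension of $\Lie\cI$ by $\hg_\F$. Since $\dot g^{-1}\sigma(\cI)\dot g\subset\cI$, the elements of $\cI(R)$ lifting $1$ act on $\cD(R)$, without changing the image in $\Spf\cR$. The derivative of this action is the map
\[\Lie\cI\to\mathfrak d,\qquad H\mapsto((\Theta-1)H,\ H\bar Y).\]
It is injective, and by Lemma \ref{contract} its cokernel has dimension $\dim\hG$. Choose $\Spf S\to\cD$ so that the directions $x_i$ give a basis of the cokernel.

Every point of $\cD(R)$ is conjugate to a point of $\Spf S$, by induction on the length of $R$. Indeed, suppose that it comes from $\Spf S$ modulo an ideal $J$ killed by the maximal ideal. Lift the latter point to $R$, with the same image in $\Spf S_z$ as the given one. The difference lies in $J\otimes\mathfrak d$, and is removed by changing the $x_i$ and acting by $1+J\otimes\Lie\cI$.

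A tangent vector of $\Spf S$ which dies in $\Spf\cR$ lies in the image of $\Lie\cI$ by Lemma \ref{rigid}, and so is zero. Hence $\cR\to S$ is surjective.
\end{proof}

Let $A\in L\cG(S)$ be the universal matrix. By Proposition \ref{kisin}(3), the crystalline locus differs from $M_a$ by the series $\Psi_A$. We show that this series is $p$-adically close to $1$.

\begin{lemma}\label{estimate}
There is $\widetilde\Psi\in\cI(S)$, congruent to $1$ modulo $p$, which has the same image as $\Psi_A$ in $\hG^{\rm ad}(S[1/p][v]/P^{2h})$.
\end{lemma}
\begin{proof}
Set $k=A'^{-1}A_0$ and $t_n=\psi^{n-1}(A_0)\cdots\psi(A_0)$, with $t_1=1$. Iterating \eqref{psi} gives
\[\Psi'=D_1D_2D_3\cdots,\qquad D_n=t_n^{-1}\psi^n(k)t_n.\]
Let $\ord$ denote the Gauss valuation with $\ord p=\ord v=1$, and let $\beta$ be the least distance from a number $\langle\alpha,a\rangle$ to $\Z$. Writing $A^{-1}A_0$ in the big cell shows that $k\equiv1\bmod v^\beta$. By \eqref{poles} and the expansion of $1/P$ in powers of $v/p$, we have
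\[\Ad(k)=1+\sum_{j\geq\beta}c_jv^j,\qquad j\in\tfrac1e\Z,\qquad\ord c_j\geq-j-2h-2.\]
The map $\psi^n$ replaces $v^j$ by $v^{p^nj}$ and preserves $\ord c_j$. Conjugation by $t_n$ lowers valuations by at most $2h(n-1)$. Therefore
\[\ord(\Ad(D_n)-1)\geq(p^n-1)\beta-2hn-2\geq n(\delta-O(1)).\]
So the product converges for the Gauss valuation, and $\Ad(\Psi_A)-1$ is a power series in $v$ of valuation at least $\delta-O(1)$.

In $S[v]/P^{2h}$, the element $v^j$ is divisible by $p^{j-2h}$ for $j\geq 2h$, and $p^{2h}$ is divisible by $v$. Hence the image of $\Psi_A$ lies in $\hG^{\rm ad}(S[v]/P^{2h})$ and is congruent to $1$ modulo $pv$. The groups $\hG^{\rm der}$ and $\hG^{\rm ad}$ have the same smooth formal group. So this image lifts to an element of $\hG^{\rm der}(S[\![v]\!])$ congruent to $1$ modulo $pv$.
\end{proof}

\begin{thm}\label{model}
Let $\tau=\tau(g)$. The map $\cR\to R^\tau$ factors through $S$. There is a surjection
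\[S_{a,z}[\![x_1,\dots,x_{\dim\hG}]\!]\to R^\tau\]
which agrees with $S\to R^\tau$ modulo $\varpi$. It identifies $\Spec R^\tau$ with a union of irreducible components.
\end{thm}
\begin{proof}
An element of $R^\tau$ is zero if it vanishes at all $\overline\Q_p$-points. So the first claim follows from Propositions \ref{kisin} and \ref{chart}, where Lemma \ref{types} ensures that the element $g$ is the same for all points. The resulting map $S\to R^\tau$ is surjective by Lemma \ref{restrict}.

The point $\widetilde\Psi^{-1}A$ of $M(\eta)$ defines a map $S_z\to S$. Extend it to an endomorphism of $S$ fixing each $x_i$. This endomorphism is the identity modulo $\varpi$, so it is an automorphism. Compose it with $S\to R^\tau$. The action of $L^+\cG$ on $M(\eta)(\overline\Q_p)$ factors through the adjoint group modulo $P^{2h}$. So by Lemma \ref{estimate} and Proposition \ref{kisin}(3), the composite kills the ideal of $M_a$. The last claim follows by comparing dimensions.
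\end{proof}

For $y\in W$, set $g_y=\bar gt_{-y\eta}=t_{\bar\mu-\bar wy\eta}\bar w$. We call the types $\tau(g_y)$ \emph{extremal}.

\begin{lemma}\label{torus}
The ring $R^{\tau(g_y)}$ is a nonzero domain. It has a point whose restriction to an open subgroup of $G_{\Q_p}$ is crystalline with values in $\hT$.
\end{lemma}
\begin{proof}
Let $[\rb]$ be a tame lift of $\rb$ which normalizes $\hT$, and let $G_{\Q_p}$ act on $\hT$ through it. Let $\chi\in Z^1(G_{\Q_p},\hT(\cO))$ be the corestriction of $y\eta$ composed with a Lubin--Tate character of $\Q_{p^r}$. It is crystalline with Hodge--Tate cocharacter $y\eta$, and its reduction is given on inertia by the point $(\sigma-\bar w)^{-1}\bar wy\eta$. If $[\bar\chi]$ is the Teichm\"uller lift of this reduction, then $\chi[\bar\chi]^{-1}[\rb]$ is the required point. The reduced ring $R^{\tau(g_y)}$ has only one minimal prime by Theorem \ref{model} and Proposition \ref{branch}(2).
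\end{proof}

Let $\mathcal Z$ be the group of cycles on $\Spec R_{\rb}$ generated by the components of the schemes $\Spec R^\tau/\varpi$, for all tame $\tau$.

\begin{cor}\label{mult}
There is an additive function $m$ on $\mathcal Z$ such that, for every tame $\tau$ and every minimal prime $\fp$ of $R^\tau$,
\[m\bigl(Z(R^\tau/(\fp,\varpi))\bigr)=\begin{cases}\sgn(y)&\text{if }\tau\cong\tau(g_y),\\0&\text{if $\tau$ is not extremal.}\end{cases}\]
\end{cor}
\begin{proof}
Let $\fP$ be a minimal prime of $R^\tau/\varpi$. The matrix $\bar B^{-1}\dot gA$ defines a map $\cU\to R_{\rb}/\fP$. By Theorem \ref{model}, its kernel $\fq$ is a $\hT$-stable prime of dimension $d$, and $R_{\rb}/\fP$ is a power series ring over $\cU/\fq$. If $\fP$ also arises from a second type, then the two maps from $\cU$ differ by an element of $\hT(R_{\rb}/\fP)$, by Lemma \ref{rigid} applied to the Artinian quotients. As both kernels are stable, they coincide. We may therefore set $m(\fP)=m(\fq)$ and apply Proposition \ref{branch}.
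\end{proof}

\section{Serre weights}

In this section, we determine the weights of a Breuil--M\'ezard system. For a $p$-restricted $\lambda\in X$, let $L(\lambda)$ be the simple $G_{\overline\F_p}$-module of highest weight $\lambda$, and let $F(\lambda)$ be its restriction to $\Gamma$. The order $\uparrow$ on weights and on alcoves is that of \cite[II.6]{J2}. We use it also on each $W_a$-coset in $\tW$.

\begin{defn}\label{BM}
A \emph{Breuil--M\'ezard system} for $\rb$ is a collection of effective cycles $Z_F$ on $\Spec R_{\rb}/\varpi$, indexed by the Serre weights, with the following property. For every irreducible $E$-representation $V$ of $\Gamma$, there are integers $n_{V,\fp}\geq0$ such that
\[Z_V:=\sum_F[\overline V:F]\,Z_F=\sum_\fp n_{V,\fp}\,Z(R^{\tau(V)}/(\fp,\varpi)).\]
Here $\fp$ runs over the minimal primes of $R^{\tau(V)}$.
\end{defn}

The Breuil--M\'ezard equations are the case in which every $n_{V,\fp}$ is $1$. Patching gives a system in which the $n_{V,\fp}$ are unknown and may be zero. Fix a system $Z$. By effectivity, each $Z_F$ lies in $\mathcal Z$.

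We recall Jantzen's decomposition pattern. In terms of baby Verma modules, set
\[d_\lambda(\nu)=[\widehat Z_1(\nu+\sigma\eta-\eta):\widehat L_1(\lambda)],\qquad\lambda^\flat=\lambda+\eta-\sigma\eta.\]
The function $d_\lambda$ is $W$-invariant and $d_\lambda(\lambda^\flat)=1$. It is supported on elements $\nu\in\sigma(W_a)\lambda^\flat$ with $|\nu|=O(p)$ \cite[II.9]{J2}. If $g=t_\mu w$ is close to $\bar g$, then
\begin{equation}\label{jantzen}
[\overline{V(g)}:F(\lambda)]=\sum_{\xi\in X}d_\lambda(\mu+(\sigma-w)\xi)
\end{equation}
for all restricted $\lambda$; see \cite[\S4]{J1} and \cite[\S10.1]{GHS}. The latter reference takes $\eta$ to be $\pi$-invariant, which can be arranged by a central extension of $G$ by $\mathbb G_m$.

\begin{lemma}\label{unique}
Let $t_\mu w$ be close to $\bar g$, and let $\mathfrak O\subset X$ be a $\sigma(W_a)$-orbit. Suppose that $\nu=\mu+(\sigma-w)\xi$ lies in $\mathfrak O$ and that $|\nu|=O(p)$. Then $|\xi|$ is bounded, and $\omega=\mu-w\xi$ lies in $p\cC$. Moreover, $\omega$ depends only on $\mathfrak O$ and on $\mu$ modulo $Q$. In particular, $\xi$ is determined by $(\mu,w,\mathfrak O)$.
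\end{lemma}
\begin{proof}
We have $(p-1)|\xi|\leq|\nu-\mu|$, which gives the first two claims. The congruence $(\sigma-1)\xi\equiv\nu-\mu\bmod Q$ determines $\xi$ modulo $Q$. It therefore determines the $\sigma(W_a)$-orbit of $\omega=\nu-\sigma\xi$, and an orbit meets $p\cC$ at most once.
\end{proof}

\subsection{Weight elimination}\label{elimsec}
We use the description of the admissible set by obtuse cones, due to Haines--He \cite{HH}. It gives
\begin{equation}\label{cone}
bz\uparrow t_\eta b\qquad\text{for all }z\in\Adm(\eta)\text{ and }b\in\tW.
\end{equation}
Their result is the case $b\in W$, and $\uparrow$ is invariant under translations.

\begin{prop}\label{elim}
We have $W(Z)\subset W^?(\rb)$.
\end{prop}
\begin{proof}
Let $F(\lambda)\in W(Z)$. If $F(\lambda)$ occurs in $\overline V$, then $Z_V\neq0$ by effectivity, and so $R^{\tau(V)}\neq0$. Choose one such $V$. By Proposition \ref{kisin}, $V=V(g)$ with $g\in\bar g\Adm(\eta)^{-1}$. By \eqref{jantzen} and Lemma \ref{unique}, we can write
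\[\lambda^\flat=\sigma(b)(\omega),\]
where $|\omega-\bar\mu|$ and $|b(0)|$ are bounded and $t_\omega b\in W_ag$.

Choose $w\in W$ such that $b'=w^{-1}t_{-\omega}\bar g$ takes $\cC$ to a dominant alcove, and set $g'=t_\omega wb$. Then $g'$ is close to $\bar g$ and lies in $W_ag$. Write $b=yt_\xi$ with $y\in W$. The term indexed by $\xi$ in \eqref{jantzen} for $g'$ is $d_\lambda(\omega+\sigma\xi)=d_\lambda(\lambda^\flat)=1$. Hence $R^{\tau(g')}\neq0$. Proposition \ref{kisin} and Lemma \ref{types} now give
\[b^{-1}b'=g'^{-1}\bar g\in\Adm(\eta).\]
By \eqref{cone}, $b'\uparrow t_\eta b$. Since $\sigma(t_\eta b)(\omega)=\lambda+\eta$, the dominant weight $\lambda'=\sigma(b')(\omega)-\eta$ satisfies $\lambda'\uparrow\lambda$. Finally, $\sigma(b')\bar gb'^{-1}=\sigma(b')t_\omega w$ lies in $t_{\lambda'+\eta}W$. So $F(\lambda)\in W^?(\rb)$.
\end{proof}

\subsection{The character formula}
By Corollary \ref{mult}, $m(Z_V)=0$ unless $V$ is one of the $V(g_y)$, and
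\[m(Z_{V(g_y)})=\sgn(y)\,n_y.\]
Here $n_y$ is the coefficient of the unique component of $R^{\tau(g_y)}$ in Definition \ref{BM}.

\begin{prop}\label{rank}
The integer $n_y$ does not depend on $y$.
\end{prop}
\begin{proof}
Let $c$ be a sufficiently large bounded constant. For $w\in W$, define an element of the group ring of $X$ by
\[f_w=\sum_\mu m(Z_{V(t_\mu w)})\,[\mu],\]
where $\mu$ runs over the elements of $\bar\mu-\eta+Q$ with $|\mu-\bar\mu|\leq c$. By Lemma \ref{types}, the types $\tau(w,\mu)$ which occur here are distinct. Hence
\[f_w=0\ \text{ for }w\neq\bar w,\qquad f_{\bar w}=\sum_y\sgn(y)\,n_y\,[\bar\mu-\bar wy\eta].\]

Now expand $f_w$ using \eqref{jantzen}. Choose a highest weight $\lambda$ for each element of $W(Z)$. As in the proof of Proposition \ref{elim}, $F(\lambda)$ occurs in some $V(t_\mu w)$ with $t_\mu w\in\bar g\Adm(\eta)^{-1}$. Lemma \ref{unique} gives a point $\omega_\lambda$ at bounded distance from $\bar\mu$, independent of $\mu$ and $w$, such that every nonzero term of \eqref{jantzen} has $\mu=\omega_\lambda+w\xi$. Conversely, the $\xi$ with $d_\lambda(\omega_\lambda+\sigma\xi)\neq0$ are bounded and lie in one coset of $Q$. For large $c$, all the points $\omega_\lambda+w\xi$ are therefore in the range of summation. Thus
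\[f_w=\sum_\lambda m(Z_{F(\lambda)})\sum_\xi d_\lambda(\omega_\lambda+\sigma\xi)\,[\omega_\lambda+w\xi].\]

This shows that $f_w$ and $f_{s_\alpha w}$ have the same image in the group ring of $X/\Z\alpha^\vee$, for every root $\alpha$. So the image of $f_{\bar w}$ is zero. The orbit $W\eta$ lies on a sphere, so a line parallel to $\alpha^\vee$ which meets it does so in exactly two points, exchanged by $s_\alpha$. We conclude that $n_y=n_{sy}$ for every reflection $s$.
\end{proof}

Write $n_Z$ for the common value of the $n_y$. Define integers $c_\lambda(\nu)$ by
\[\ch L(\lambda)\cdot\sum_{y\in W}\sgn(y)[y\eta]=\sum_{\nu\in X}c_\lambda(\nu)[\nu].\]

\begin{thm}\label{formula}
For every restricted $\lambda$,
\[m(Z_{F(\lambda)})=n_Z\sum_{\xi\in X}c_\lambda(\bar\mu+(\sigma-\bar w)\xi).\]
\end{thm}
\begin{proof}
Set $\Delta=\sum_y\sgn(y)\theta_{y\eta}$, a virtual character of $T_{\bar w}(\F_p)$. The sum in the statement is the inner product $\langle F(\lambda)\cdot\Delta,\theta_{\bar\mu}\rangle$ on this group, where $F(\lambda)$ stands for its Brauer character. Both sides thus extend additively to the Grothendieck group of $\F[\Gamma]$. As the decomposition map is surjective, it suffices to compare them on the reductions $\overline V$.

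By the Weyl denominator formula, $\Delta$ vanishes on the non-regular elements. For regular $t\in T_{\bar w}(\F_p)$, we have $V(t)=\sum_\theta\langle V,R_{T_{\bar w}}(\theta)\rangle\,\theta(t)$ by \cite[(7.6.2)]{DL}. Therefore
\[\langle V\cdot\Delta,\theta_{\bar\mu}\rangle=\sum_y\sgn(y)\langle V,R_{T_{\bar w}}(\theta_{\bar\mu-y\eta})\rangle=\sum_y\sgn(y)\langle V,V(g_y)\rangle.\]
By Proposition \ref{rank}, $n_Z$ times the last sum is $m(Z_V)$.
\end{proof}

\begin{thm}\label{local}
The following are equivalent:
\begin{enumerate}
\item $W(Z)$ contains an obvious weight;
\item $Z_{V(g_y)}\neq0$ for some $y\in W$;
\item $W(Z)=W^?(\rb)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $F(\lambda)\in W^?(\rb)$, and let $\lambda'$ be as in \eqref{W?}. By Lemma \ref{types}, there are $y\in W$ and $\xi\in X$ with
\begin{equation}\label{witness}
\sigma(y)(\lambda'+\eta)=\bar\mu+(\sigma-\bar w)\xi.
\end{equation}
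If $\lambda'=\lambda$, this gives $\sigma(y)(\lambda^\flat)=(\bar\mu-\bar wy\eta)+(\sigma-\bar w)(\xi-y\eta)$. Then $F(\lambda)$ occurs in $\overline{V(g_y)}$ by \eqref{jantzen}. So (1) implies (2). Since $F(\bar\mu-\eta)$ is obvious, (3) implies (1).

Assume (2), so that $n_Z>0$. The function $c_\lambda$ is anti-invariant under $W$, and it is supported on elements $\nu\in\sigma(W_a)(\lambda+\eta)$ with $|\nu|\leq ph$. By \eqref{witness} and Lemma \ref{unique}, the weight $\lambda$ is $p$-regular, and only the index $\xi$ can contribute to the sum in Theorem \ref{formula}. Hence
\[m(Z_{F(\lambda)})=\pm n_Z\,c_\lambda(\lambda'+\eta).\]

The integer $c_\lambda(\lambda'+\eta)$ is the coefficient of the Weyl character of $\lambda'$ in $\ch L(\lambda)$. Lusztig's character formula holds for restricted weights once $p$ exceeds a bound depending only on $h$ \cite{AJS,Fi}, and we take $\delta$ larger than this bound. The formula says that this coefficient is $\pm P_{w_0b',w_0b}(1)$. Here $w_0$ is the longest element of $W$, and $b',b\in W_a$ correspond to the dominant $p$-alcoves containing $\lambda'$ and $\lambda$. On dominant alcoves, $\uparrow$ agrees with the Bruhat order \cite{Wa}, so $w_0b'\leq w_0b$. The Kazhdan--Lusztig polynomial then has constant term $1$ and nonnegative coefficients. Thus $Z_{F(\lambda)}\neq0$. Together with Proposition \ref{elim}, this proves (3).
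\end{proof}

A solution of the Breuil--M\'ezard equations satisfies (2) by Lemma \ref{torus}. This completes the proof of Theorem \ref{main}.

\subsection{Connections to automorphic forms}
We now use the notation of Theorem \ref{unitary}. Let $G$ be a reductive model over $\Z_p$ of $(\mathrm{Res}_{K^+/\Q}\mathbf G)_{\Q_p}$. It satisfies our hypotheses, with $h=n$. For a compact open subgroup $U^p$ away from $p$, set
\[H(U^p)=\cO\bigl[\mathbf G(K^+)\backslash\mathbf G(\mathbb A_{K^+}^\infty)/U^p\ker(G(\Z_p)\to\Gamma)\bigr].\]
Since $[K(\zeta_p):K]=p-1>n$, the group $\mathbf G(K^+)$ has no element of order $p$. So $H(U^p)$ is projective over $\cO[\Gamma]$. Let $\mathfrak m$ be the maximal ideal of the Hecke algebra attached to $\bar r$. We say that $\bar r$ is \emph{modular of weight} $F$ if $H(U^p)_{\mathfrak m}\otimes_{\cO[\Gamma]}F\neq0$ for some $U^p$, and \emph{automorphic} if it is modular of some weight.

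We normalize the Galois representations $r$ attached to these forms so that $r^c\cong r^\vee\varepsilon^{n-1}$. They have Hodge--Tate weights $0,\dots,n-1$, and their Weil--Deligne representations agree on inertia with the local Langlands parameters \cite{C2}. At each inert place above $p$, twist by a crystalline character $\chi$ with $\chi\chi^c=\varepsilon^{1-n}$, chosen so that the twist has sign $(-1)^{n-1}$. By Shapiro's lemma, the restrictions of $r$ above $p$ then form an $L$-parameter for $G$. Its Hodge--Tate cocharacter has consecutive entries, and we take it as $\eta$. In the same way $\bar r$ gives $\rb$. The set $W^?(\rb)$ does not depend on the choice of the characters $\chi$.

We need Lanard's theorem \cite{La} on level zero representations of unramified classical groups in odd residue characteristic. It says that if an irreducible smooth representation of $G(\Q_p)$ contains the irreducible representation $V$ of $\Gamma$, then its Langlands parameter restricts to $\tau(V)$ on inertia. Combined with base change \cite{Mok,KMSW}, it shows that every automorphic lift of $\bar r$ which occurs with type $V$ gives a point of $R^{\tau(V)}$.

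\begin{prop}\label{patch}
For each $U^p$, there is a Breuil--M\'ezard system $Z$ such that $W(Z)$ is the set of modular weights of $\bar r$ at level $U^p$.
\end{prop}
\begin{proof}
We use the Taylor--Wiles--Kisin construction of \cite{CHT,Th}, which is carried out with inert places above $p$ in \cite{KM} for $n=2$. We check that its numerical input does not depend on the splitting of the bad places.

Let $\Sigma$ be a finite set of finite places of $K^+$ containing those above $p$ and those at which $K$ or $U^p$ is ramified. For $v\in\Sigma$, let $R_v$ be the polarized lifting ring with fixed multiplier. If $v\nmid p$, replace it by its maximal reduced flat quotient, which has dimension $1+n^2$ whether or not $v$ splits \cite[Theorem A]{BG}. Let $R_p$ and $R^p$ be the completed tensor products over $v\mid p$ and $v\nmid p$. Then $R_{\rb}$ is a power series ring over $R_p$, and $R^\tau$ is obtained in the same way from a quotient $R_p^\tau$.

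Since $p\geq2(n+1)$, the group $\bar r(G_{K(\zeta_p)})$ is adequate \cite[Appendix]{Th}. We frame at all places of $\Sigma$ and work relative to the rings $R_v$. By \cite[Proposition 4.4]{Th}, there are sets of $q$ split Taylor--Wiles places, of every level, which kill the dual Selmer group. This choice uses only the image of $\bar r$. The places of $\Sigma$ contribute nothing to the Greenberg--Wiles formula for the relative tangent space. So the framed global rings need $q-d$ generators over the local rings, where $d=[K^+:\Q]n(n-1)/2$.

Patching the modules $H(U^p)_{\mathfrak m}$ at these auxiliary levels gives a module $M_\infty$ over
\[R_\infty=(R_p\widehat\otimes R^p)[\![y_1,\dots,y_{q-d}]\!]\]
with a commuting action of $\Gamma$. It is finite projective over $S_\infty[\Gamma]$, where $S_\infty$ is a power series ring over $\cO$ in $q+n^2\#\Sigma$ variables acting through $R_\infty$. Its quotient by the augmentation ideal of $S_\infty$ is $H(U^p)_{\mathfrak m}$. The functor $M_\infty(-)=M_\infty\otimes_{\cO[\Gamma]}-$ is exact.

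By Noether normalization, $R^p[\![y_1,\dots,y_{q-d}]\!]$ is finite over a power series ring $\cO[\![\mathbf x]\!]$ of the same dimension. Let $V^\circ$ be a lattice in $V$. By the compatibility above, $M_\infty(V^\circ)$ is a finite module over $R_p^{\tau(V)}[\![\mathbf x]\!]$. It is free over $S_\infty$, and
\[\dim R_p^{\tau(V)}[\![\mathbf x]\!]=1+n^2\#\Sigma+d+(q-d)=\dim S_\infty\]
if this ring is nonzero. So $M_\infty(V^\circ)$ is zero or maximal Cohen--Macaulay. Similarly, $M_\infty(F)$ is free over $S_\infty/\varpi$, so its cycle in dimension $\dim S_\infty-1$ is nonzero exactly when $F$ is modular at level $U^p$. By exactness, these cycles satisfy the equations of Definition \ref{BM}, with $n_{V,\fp}$ the generic ranks of $M_\infty(V^\circ)$. They are therefore pulled back from $R_p$, and pulling them back to $R_{\rb}$ gives $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary}]
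Case (1) follows from Proposition \ref{patch}, Proposition \ref{elim} and Theorem \ref{local}. In case (2), it suffices to find an automorphic lift of $\bar r$ which occurs with the extremal type $V=V(g_1)$.

Choose a solvable totally real extension $K'^+/K^+$, unramified at $p$ and linearly disjoint from the field cut out by $\bar r$ and $\zeta_p$. We can arrange that $K'=KK'^+$ is unramified over $K'^+$ at all finite places and split at the places above $\Sigma$ \cite[Lemma 4.1.2]{CHT}. By base change, $\bar r|_{G_{K'}}$ is automorphic. The split case of the conjecture \cite[Theorem 9.1.6]{LLLM} shows that it is modular of an obvious weight. By Theorem \ref{local}, it has an automorphic lift of extremal type. This lift is potentially diagonalizable by Lemma \ref{torus}.

The points of $R^{\tau(V)}$ are also potentially diagonalizable. By \cite[\S5]{BG}, a polarized $\bar r$ which is irreducible on $G_{K(\zeta_p)}$, with $p\geq2(n+1)$, has a polarized lift on any prescribed local components, provided that those above $p$ are regular and potentially diagonalizable. The places involved need not split. So $\bar r$ has a lift $r$ which gives a point of $R^{\tau(V)}$. By the automorphy lifting theorem for potentially diagonalizable representations \cite[Theorem 4.2.1]{BLGGT}, $r|_{G_{K'}}$ is automorphic. By solvable descent, $r$ comes from a cuspidal representation $\Pi$ of $\mathrm{GL}_n(\mathbb A_K)$, which is tempered by \cite{C1}.

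Since $\mathbf G$ is quasi-split at the finite places, the local packets of $\Pi$ on $\mathbf G$ are nonempty. Since $\Pi$ is cuspidal, every choice of members of these packets, almost all unramified, is automorphic \cite[Theorem 1.7.1]{KMSW}. It remains to find a member of the packet at $p$ which contains $V$.

The centralizer of $\tau(V)$ is $\hT$. So the Langlands parameters extending $\tau(V)$ have no monodromy and send Frobenius to a fixed coset of $\hT$. Up to conjugacy, any two differ by an element of the identity component of the Frobenius invariants in $\hT$. Hence they are all discrete parameters for one Levi subgroup, and are unramified twists of each other. Now take any irreducible representation of $G(\Q_p)$ which contains $V$. By Lanard's theorem, it is a subquotient of the parabolic induction of a member $\pi_0$ of one of these discrete packets. Twist $\pi_0$ by an unramified character so that its parameter becomes that of $\Pi$ at $p$. This does not change the restriction of the induced representation to $G(\Z_p)$, so some constituent still contains $V$. As the parameter is tempered, that constituent lies in the required packet.
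\end{proof}

\end{document}
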